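\documentclass{amsart}

\usepackage{amssymb}
\usepackage{amsmath}

\newcommand{\CP}{\mathbb{CP}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\dfc}{\operatorname{def}}
\newcommand{\slk}{\operatorname{sl}}
\newcommand{\dbar}{\bar\partial}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\begin{document}
\title[Symplectic structures with an overtwisted end]
{Existence of symplectic structures on $4$-manifolds with an overtwisted end}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which almost complex $4$-dimensional cobordisms with overtwisted concave end are symplectic. A rational cohomology class contains a symplectic form if and only if a multiple of it is dual to a surface that violates the adjunction inequality. In particular, an exact form exists if and only if the slice-Bennequin inequality fails in the cobordism. This settles the dimension in which the $h$-principle of Eliashberg and Murphy breaks down. On closed $4$-manifolds we obtain symplectic forms with one conical singular point in every real class of positive square, and sharp existence criteria for such forms and for near-symplectic forms. We also deduce an asymptotic formula for the minimal genus function.
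\end{abstract}
\maketitle

\section{Introduction}

Near-symplectic forms and broken Lefschetz fibrations were developed in order to carry symplectic methods over to general smooth $4$-manifolds. A closed oriented $4$-manifold with $b^+>0$ has a closed $2$-form which is symplectic away from finitely many circles. Taubes showed that nonzero Seiberg--Witten invariants force these circles to bound pseudoholomorphic curves \cite{T}, and Auroux, Donaldson and Katzarkov realized them as the folds of a broken Lefschetz pencil \cite{ADK}. Topological constructions of such pencils followed in \cite{GK2, B, Lek}, and one can now prescribe the singular circles \cite{BS}. Less is known about the part of the manifold where the form is symplectic. This part has concave boundary, which is overtwisted by a result of Honda \cite{H}. The underlying existence question is therefore the following. \emph{Which almost complex structures and cohomology classes are realized by symplectic forms on a $4$-manifold with overtwisted concave boundary?}

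In dimensions six and higher, Eliashberg and Murphy proved that every almost complex cobordism with overtwisted concave end and nonempty convex end is exact symplectic \cite{EM}. Their theorem holds in dimension four when the convex end is overtwisted as well. Without this assumption it is false, as they point out, by the gauge theoretic results of \cite{KM, MR}. In this article we find the exact condition in dimension four, for an arbitrary convex end, which may be empty.

The condition concerns smooth surfaces. Let $W$ be a cobordism from $(Y_-,\xi_-)$ to $(Y_+,\xi_+)$ with an almost complex structure $J$. Call a surface $S\subset W$ \emph{transverse} if $\partial S$ is a positively transverse link in $Y_+$, possibly empty. Its \emph{defect} is
\[
\dfc(S)=\chi(S)+S\cdot S-\langle c_1(J),S\rangle ,
\]
where the last two terms are computed relative to $\xi_+$ as in Section~\ref{Sec:Defect}. Symplectic surfaces have defect zero, and the adjunction inequality is the statement $\dfc(S)\le 0$. Our main theorem is:

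\begin{theorem}\label{main}
Let $(W,J)$ be a connected almost complex $4$-dimensional cobordism from $(Y_-,\xi_-)$ to $(Y_+,\xi_+)$, with $\xi_-$ overtwisted. Let $A\in H_2(W,Y_+;\Z)$, and assume $A\cdot A>0$ if $Y_+$ is empty. The following are equivalent.
\begin{enumerate}
\item[(i)] There is a symplectic form on $W$ in the homotopy class of $J$, concave along $Y_-$ and weakly convex along $Y_+$, whose class in $H^2(W,Y_-;\R)$ is Poincar\'e dual to $A$.
\item[(ii)] Some positive multiple of $A$ is represented by a connected transverse surface $S$ with $\dfc(S)>0$, and with $\partial S\neq\emptyset$ if $Y_+\neq\emptyset$.
\end{enumerate}
\end{theorem}

Thus a surface violating the adjunction inequality plays the role that an overtwisted disk plays in dimension three. The case $A=0$ gives the four-dimensional counterpart of the main theorem of \cite{EM}.

\begin{corollary}\label{Liouville}
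Let $(W,J)$ be as above, with $Y_+$ nonempty and connected. Then $W$ is a Liouville cobordism from $\xi_-$ to $\xi_+$, in the homotopy class of $J$, if and only if the slice-Bennequin inequality fails in $W$. This means that some nonempty transverse link $L\subset Y_+$ bounds a Seifert surface $P\subset Y_+$ and a surface $S\subset W$ homologous to $P$, without closed components, such that $\slk(L,P)>-\chi(S)$.
\end{corollary}

Now let $X$ be a closed connected oriented $4$-manifold. Following \cite{EM}, a symplectic form on $X\setminus\{p\}$ has a \emph{conical singularity} at $p$ if a punctured ball around $p$ is the negative half of the symplectization of a contact $3$-sphere, called the \emph{link}. A tight link is standard and can be filled in by a ball, so the overtwisted case is the one of interest. Write $g(A)$ for the least genus of a connected surface representing $A\in H_2(X;\Z)$, and for $A\cdot A>0$ put
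\[
N(A)=\inf_{k\ge1}\ \frac{2g(kA)-2-k^2A\cdot A}{k}\ \in[-\infty,\infty).
\]

\begin{theorem}\label{closed}
{\rm(a)} Every class in $H^2(X;\R)$ of positive square contains a symplectic form with a single conical singularity.

{\rm(b)} Let $J$ be an almost complex structure on $X\setminus\{p\}$, let $K=-c_1(J)$, and let $A\in H_2(X;\Z)$ have positive square. There is such a form dual to $A$, homotopic to $J$ and with overtwisted link, if and only if $K\cdot A>N(A)$.
\end{theorem}

The same criterion decides the existence of near-symplectic forms.

\begin{corollary}\label{near}
Let $Z\subset X$ be a nonempty link, with one of the two standard near-symplectic models chosen along each component. Let $J$ be an almost complex structure on $X\setminus Z$ compatible with the models near $Z$, and let $A\in H_2(X\setminus Z;\Z)$ have positive square. There is a near-symplectic form with zero set $Z$, homotopic to $J$, equal near $Z$ to a positive multiple of the models, and with class in $H^2(X,Z;\R)$ dual to $A$, if and only if some positive multiple of $A$ is represented by a connected surface in $X\setminus Z$ of positive defect.
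\end{corollary}

Passing from surfaces to forms and back again, we obtain a statement about arbitrary smooth $4$-manifolds in which no symplectic structure appears.

\begin{theorem}\label{genus}
If $A\in H_2(X;\Z)$ has positive square, then
\[
\lim_{k\to\infty}\frac{2g(kA)-2-k^2A\cdot A}{k}=N(A).
\]
Moreover, $\limsup\,(2g(B_k)-2-B_k\cdot B_k)/k\le N(A)$ for any integral classes $B_k$ such that $B_k/k\to A$ in $H_2(X;\R)$.
\end{theorem}

The closest earlier work, besides \cite{EM}, is the construction of near-symplectic forms by Gay and Kirby \cite{GK1}. They start from a closed surface whose complement needs no $3$-handles, make it symplectic by adding a trivial handle, and use that handle to obtain a concave neighborhood with overtwisted boundary. We borrow this idea in the proof that (ii) implies (i), and for integral classes Theorem~\ref{closed}(a) can be read off from their argument after a small rearrangement. They remarked that the adjunction inequality is always violated in their construction. The implication from (i) to (ii) shows that no construction can avoid this. Its proof uses a version of Donaldson's theorem \cite{D} for manifolds with concave ends, which we prove in full with the help of the Lov\'asz local lemma.

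Section~\ref{Sec:Defect} contains the definitions and the results we quote. We construct forms from surfaces in Section~\ref{Sec:Forms} and surfaces from forms in Section~\ref{Sec:Surfaces}. The statements above are deduced in Section~\ref{Sec:Proofs}.

\section{Cobordisms, contact surgery and the defect}\label{Sec:Defect}

Manifolds are smooth and oriented, surfaces are compact and properly embedded, and contact structures are positive and cooriented. A disconnected contact manifold is called overtwisted if one of its components is.

An \emph{almost complex cobordism} $(W,J)$ is a compact connected $4$-manifold with $\partial W=Y_+\sqcup -Y_-$ and $Y_-\neq\emptyset$, together with contact structures $\xi_\pm$ on $Y_\pm$ and an almost complex structure $J$ for which the oriented planes $\xi_\pm$ are complex lines. Homotopies of $J$ are taken through such structures. The positively oriented complex structures on $\R^4$ form a space homotopy equivalent to $S^2$, and those making a given oriented plane complex form a contractible subspace. So any two choices of $J$ can be made to agree along $Y_+$. They then have a \emph{difference class} in $H^2(W,Y_+;\Z)$, which is the obstruction to a homotopy over the relative $2$-skeleton. Twice this class is the difference of their first Chern classes.

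A \emph{symplectic structure} on $(W,J)$ is a pair $(\omega,\alpha)$, where $\omega$ is a symplectic form and $\alpha$ is a contact form for $\xi_-$, such that $\omega|_{TY_-}=d\alpha$, $\omega|_{\xi_+}>0$, and $J$ is homotopic to an $\omega$-compatible structure. A collar of $Y_-$ is then a piece of the symplectization of $\alpha$. The class $[\omega,\alpha]\in H^2(W,Y_-;\R)$ takes the value $\int_C\omega-\int_{\partial C}\alpha$ on a relative cycle $C$. This is the precise meaning of (i) in Theorem~\ref{main}. The structure is \emph{Liouville} if $\omega$ has a primitive restricting to contact forms for $\xi_\pm$ on $Y_\pm$. A Liouville cobordism can be glued below any symplectic cobordism with matching concave end, after we multiply its form by a small constant and insert a piece of the symplectization.

\begin{theorem}[Eliashberg--Murphy {\cite[Theorem 1.1]{EM}}]\label{EM}
An almost complex $4$-dimensional cobordism whose two ends are both nonempty and overtwisted has a Liouville structure in the given homotopy class.
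\end{theorem}

We need two standard facts about the contact $(+1)$-surgery $Y_\Lambda$ along a Legendrian knot $\Lambda\subset Y$.
\begin{enumerate}
\item[(S1)] The trace of the surgery, turned upside down, is a Weinstein cobordism from $Y_\Lambda$ to $Y$, in which $\Lambda$ bounds the Lagrangian cocore. This is the cancellation lemma of Ding and Geiges \cite{DG}; see also \cite[Section 6.4]{Ge}.
\item[(S2)] If $\Lambda$ is a stabilization of $\Lambda_0$, then $Y_\Lambda$ is overtwisted. Indeed, take $\Lambda$ inside a standard neighborhood of $\Lambda_0$. A Legendrian push-off of $\Lambda_0$ on the boundary of this neighborhood has the surgery slope. In $Y_\Lambda$ it therefore bounds a disk inducing its contact framing.
\end{enumerate}

Let $S\subset W$ be a transverse surface. Along $\partial S$ choose an outward normal $n$ and a nowhere zero section $v$ of $\xi_+$. Let $e(S,v)$ be the Euler number of the normal bundle of $S$ relative to $v$, and let $c_1(S,v)$ be the Chern number of $(TW,J)|_S$ relative to the complex frame $(n,v)$. We define
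\[
\dfc(S)=\chi(S)+e(S,v)-c_1(S,v).
\]

\begin{lemma}\label{defect}
{\rm(a)} The defect is even, is independent of $v$, and is unchanged by homotopies of $J$. It vanishes if $S$ is $J$-complex.

{\rm(b)} Adding a trivial handle to $S$, or joining two components by a tube, lowers the defect by $2$.

{\rm(c)} Two components of $S$ which meet the same component of $Y_+$ can be joined without changing the defect or the class $[S]\in H_2(W,Y_+)$.

{\rm(d)} If $S$ is homologous to a connected Seifert surface $P\subset Y_+$ for $\partial S$, then $\dfc(S)=\chi(S)+\slk(\partial S,P)$.
\end{lemma}

\begin{proof}
A change of $v$ alters $e$ and $c_1$ by the same amount. Since $\partial S$ is positively transverse, $TW|_S$ has a complex structure $J_S$ for which $TS$ is complex, and so is $\xi_+$ along $\partial S$. Its relative Chern number is $\chi(S)+e(S,v)$. Hence $\dfc(S)$ is twice the difference class of $J_S$ and $J$, which proves (a). In (b) only $\chi$ changes. For (d), choose $v$ so that it extends over $P$. Then $c_1(S,v)=0$, while $e(S,v)$ is the intersection number of $S$ with its push-off, which is $\slk(\partial S,P)$.

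For (c), join the boundaries of the two components by a Legendrian arc. After a transverse isotopy of $\partial S$, the arc has a neighborhood in which $\xi_+=\ker(dz+x\,dy)$, the arc is $\{x=z=0,\ |y|\le1\}$, and $\partial S$ is the pair of lines $\{x=0,\ y=\pm1\}$. Replace these lines by the half twist
\[
z\longmapsto(\pm\epsilon\sin\varphi(z),\ \pm\cos\varphi(z),\ z),
\]
where $\varphi$ runs from $0$ to $\pi$, or from $0$ to $-\pi$. For small $\epsilon$ the new link is positively transverse. It is obtained by an oriented band move, which we realize by a saddle in a collar of $Y_+$. Take $v=\partial_x$ in this neighborhood. The saddle lowers $\chi$ by $1$. It does not change $c_1(S,v)$, because $(n,\partial_x)$ is a frame over the whole region involved. It changes $e(S,v)$ by the sign of the new crossing, and we choose this sign to be positive.
\end{proof}

\section{From surfaces to symplectic forms}\label{Sec:Forms}

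\begin{proposition}\label{forms}
Let $(W,J)$ have overtwisted negative end. Let $S_1,\dots,S_r$ be connected transverse surfaces of positive defect, let $t_1,\dots,t_r>0$, and put $A=\sum t_i[S_i]$. Assume one of the following:
\begin{enumerate}
\item[(a)] $r=1$ and $\partial S_1\neq\emptyset$;
\item[(b)] $Y_+=\emptyset$, the surfaces meet only in positive transverse double points, and $A\cdot S_i>0$ for all $i$.
\end{enumerate}
Then $(W,J)$ has a symplectic structure whose class is dual to $A$.
\end{proposition}

The concave neighborhoods in the proof are of the kind constructed in \cite{Ga, GS, LM}. We write them out because we need to locate a Legendrian knot in their boundary.

\begin{proof}
\emph{Step 1: a compressing disk.} Add $\dfc(S_i)/2$ trivial handles to each $S_i$, so that now $\dfc(S_i)=0$. One of the new handles of $S_1$ contains curves $\gamma$ and $\gamma^*$ meeting once, where $\gamma$ bounds a disk $D$ with interior disjoint from the surfaces. Since $D$ and the handle lie in a common $3$-ball, the normal direction to $\gamma$ in $S_1$ extends to a nowhere zero normal field on $D$.

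\smallskip
\emph{Step 2: a concave neighborhood.} On the normal disks of $S_i$ we use polar coordinates $(u_i,\theta_i)$, where $u_i=\pi\cdot(\text{radius})^2$ and $\theta_i\in\R/\Z$. Near $\gamma$ we choose them so that $D$ is the part of $\{\theta_1=0\}$ lying over $\gamma$. We will construct a symplectic form $\omega$ near $Y_+\cup\bigcup S_i$, with a primitive $\lambda$ defined off the surfaces. In a thin tube around $S_i$ the primitive will be
\begin{equation}\label{lambda}
\lambda=\beta_i+(u_i-t_i)\psi_i ,
\end{equation}
where $\beta_i$ is a $1$-form on $S_i$ minus the double points, and $\psi_i$ is a connection form on the normal circle bundle, with $\psi_1=d\theta_1$ near $\gamma$.

In case (a) we drop the index. As $S\setminus\gamma$ is connected and has boundary in $Y_+$, the trivialization of the normal bundle near $\gamma$ extends over $S$. Take a collar $[-1,0]\times Y_+$, with coordinate $\tau$, in which $S$ is a product. Choose a contact form $\alpha_+$ for $\xi_+$ which equals $dz+u'd\theta$ near $\partial S$, in polar coordinates $(u',\theta)$ inducing the framing just chosen. With $u=e^\tau u'$ we have $e^\tau\alpha_+=e^\tau dz+u\,d\theta$. Extend $(u,\theta)$ to a tube $S\times\{u<u_0\}$. Extend $e^\tau dz$ to a $1$-form $\beta$ on $S$ with $d\beta>0$, which is possible by Stokes' theorem because $\int_{\partial S}dz>0$. Let $b(u)$ be a nonincreasing function equal to $t$ near $0$ and to $0$ for $u\ge u_0/2$. Put
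\[
\lambda=\beta+(u-b(u))\,d\theta\ \text{ on the tube},\qquad \lambda=e^\tau\alpha_+\ \text{ on the rest of the collar}.
\]
On the tube, $\omega=d\lambda=d\beta+(1-b'(u))\,du\wedge d\theta$. So $\omega$ extends symplectically over $S$ and is positive on $\xi_+$. The Liouville field $\zeta$ of $\lambda$ satisfies $d\tau(\zeta)=1$ on the collar.

In case (b), choose the tubes so that $(u_i,\theta_i,u_j,\theta_j)$ are coordinates near each point of $S_i\cap S_j$, with $\psi_i=d\theta_i$ and $\psi_j=d\theta_j$. Write $d\psi_i=-\sigma_i$, where $\sigma_i$ is a $2$-form on $S_i$ with integral $S_i\cdot S_i$. Let $\Omega_i$ be an area form on $S_i$ of total area $A\cdot S_i$, equal to $du_j\wedge d\theta_j$ near the double points. Then
\[
\int_{S_i}(\Omega_i-t_i\sigma_i)=\sum_{j\ne i}t_j\,S_i\cdot S_j .
\]
This is the condition for $\Omega_i-t_i\sigma_i$ to have a primitive $\beta_i$, away from the double points, which equals $(u_j-t_j)d\theta_j$ near each point of $S_i\cap S_j$. The formulas \eqref{lambda} for different $i$ then agree on overlaps. The form $\omega=d\lambda=\Omega_i+d(u_i\psi_i)$ is smooth and symplectic for small $u_i$.

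In both cases we may add to $\beta_1$ a closed form supported near $\gamma\cup\gamma^*$, without changing $\omega$. We use this freedom to make $\beta_1$ vanish at every point of $\gamma$: a form dual to $\gamma^*$ removes the period, and an exact form does the rest.

Evaluating $\iota_\zeta\omega=\lambda$ on $\partial/\partial\theta_i$ gives $du_i(\zeta)=u_i-t_i<0$ near $S_i$. For small $\epsilon$, let $V$ be the union of the tubes $\{u_i\le\epsilon\}$, together with $\{\tau\ge-1/2\}$ in case (a). The field $\zeta$ points into $V$ along each face of its interior boundary, and it still does after the corners are smoothed. Hence this boundary $Y'$ is concave for $V$, with contact form $\lambda|_{Y'}$.

\smallskip
\emph{Step 3: making the boundary overtwisted.} Let $\Lambda_0=D\cap Y'$. At points of $\Lambda_0$ we have $\lambda=(\epsilon-t_1)d\theta_1$, so the contact planes there are parallel to $S_1$. Thus $\Lambda_0$ is Legendrian, and by Step~1 its contact framing is the framing induced by the disk $D\setminus\operatorname{Int}V$. Let $\Lambda$ be a stabilization of $\Lambda_0$. Contact $(+1)$-surgery on $\Lambda$ is smooth surgery on $\Lambda_0$ with the disk framing. Its trace is therefore a regular neighborhood $H$ of $Y'\cup (D\setminus\operatorname{Int}V)$ in $W\setminus\operatorname{Int}V$. By (S1), $\lambda$ extends over $H$ as a Liouville form. So $V'=V\cup H$ is symplectic with concave boundary $Y''=Y'_\Lambda$, and $Y''$ is overtwisted by (S2).

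\smallskip
\emph{Step 4: the almost complex structure.} Let $J'$ be an $\omega$-compatible structure on $V'$ which preserves the contact planes on $Y_+$ and $Y''$ and makes the $S_i$ complex. We claim that $J|_{V'}$ is homotopic to $J'$ relative to $Y_+$.

The pair $(V',Y_+)$ retracts onto the relative $2$-complex $(Y_+\cup\bigcup S_i\cup D,\,Y_+)$, so the difference class in $H^2(V',Y_+;\Z)$ is the only obstruction. The class of $\gamma$ is primitive in the free abelian group $H_1(Y_+\cup\bigcup S_i,Y_+)$, since $\gamma$ meets $\gamma^*$ once. Hence $H_1(V',Y_+)$ is free, and $H_2(V',Y_+)$ is generated by the $[S_i]$. Each $S_i$ has defect zero for both $J$ and $J'$, so the difference class vanishes on $[S_i]$. It is therefore zero, and the claim follows. By homotopy extension we may assume $J=J'$ on $V'$.

\smallskip
\emph{Step 5: the complement.} Now $W\setminus\operatorname{Int}V'$ is a connected almost complex cobordism from $Y_-$ to $Y''$, and both ends are overtwisted. Theorem~\ref{EM} gives it a Liouville structure, which we glue to $V'$. We obtain a symplectic form $\omega$ on $W$ in the homotopy class of $J$. It has a primitive $\lambda$ on $W\setminus\bigcup S_i$ whose restriction $\alpha$ to $Y_-$ is a contact form for $\xi_-$. By \eqref{lambda} and Stokes' theorem,
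\[
\int_C\omega-\int_{\partial C}\alpha=\sum t_i\,S_i\cdot C
\]
for every relative cycle $C$ transverse to the surfaces. So $[\omega,\alpha]$ is dual to $A$.
\end{proof}

\section{From symplectic forms to surfaces}\label{Sec:Surfaces}

We first construct surfaces of bounded defect, with no assumption on $\xi_-$. The peak sections below are Donaldson's \cite{D}. The idea of making the whole $1$-jet avoid zero is due to Auroux \cite{Au}, and transversality along contact planes appears in \cite{IMP, Mo}. In place of Donaldson's iteration we use the Lov\'asz local lemma \cite{EL}, in the following form \cite[Chapter 5]{AS}. Suppose that each of finitely many events has probability at most $q$, and is mutually independent of all but at most $d$ of the others. If $eq(d+1)\le1$, then with positive probability none of them occurs.

\begin{proposition}\label{Donaldson}
Let $(\omega,\alpha)$ be a symplectic structure on $(W,J)$. Let $b_k\in H^2(W,Y_-;\Z)$ be classes, indexed by an infinite set of positive integers, such that $b_k/k\to[\omega,\alpha]$. There is a constant $C_0$ such that, for infinitely many $k$, the dual of $b_k$ is represented by a connected transverse surface $S_k$ with $\dfc(S_k)\ge -C_0$, and with $\partial S_k\ne\emptyset$ if $Y_+\neq\emptyset$.
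\end{proposition}

\begin{proof}
\emph{Step 1: rescaling.} Attach to $W$ the end $(-\infty,0]\times Y_-$ with the form $d(e^t\alpha)$, and extend $W$ and all data slightly past $Y_+$. Choose closed forms $\omega_k\to\omega$, in the $C^\infty$ topology, which equal $\omega$ on the end and satisfy $[\omega_k,\alpha]=b_k/k$. For large $k$ they are symplectic and positive on $\xi_+$. Choose a convergent sequence of $\omega_k$-compatible structures $J_k$ preserving $\xi_+$, all equal on the end to one translation invariant structure. Let $L_k$ be a Hermitian line bundle, trivialized over the end, with relative Chern class $b_k$. Give it a connection of curvature $-2\pi ik\omega_k$, equal to $d-2\pi ike^t\alpha$ on the end.

We use the metric $k\omega_k(\cdot,J_k\cdot)$, and from now on we write $t$ for the shifted coordinate $t+\log k$. The end becomes $\{t\le\log k\}$, and on it the form $k\omega_k=d(e^t\alpha)$, the metric, $J_k$ and the connection are \emph{independent of $k$}. For $T<\log k$, let $W_T$ be the compact manifold obtained by adding $\{T\le t\le\log k\}$ to $W$.

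Let $\rho$ be a large number, to be fixed below. Around the points of a compact set there are Darboux charts of a fixed size, with uniform bounds, in which $J_k$ is standard at the center. Rescale them by $\sqrt k$, or by $e^{t/2}$ on the end. We find that if $T$ is large enough, and then $k$ is large enough, every $p\in W_T$ is the center of a Darboux chart $\{|z|<20\rho\}\subset\C^2$ for $k\omega_k$ in which $J_k$ is within $\rho^{-6}$ of the standard structure in the $C^2$ norm. For large $k$, the hypersurface $Y_+$ and the planes $\xi_+$ are also nearly flat in these charts. In a suitable unitary trivialization over the chart, the connection is $d+\frac\pi2\sum(z_jd\bar z_j-\bar z_jdz_j)$. Put $z_0=1$ and
\[
\sigma_{p,j}=h(|z|/\rho)\,z_j\,e^{-\pi|z|^2/2},\qquad j=0,1,2,
\]
where $h$ is a fixed cutoff function, equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$. Without the cutoff, these sections are holomorphic for the standard complex structure.

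\smallskip
\emph{Step 2: a transverse section.} In this step $C$ denotes constants independent of $\rho$, $T$ and $k$. Let $\mathcal P\subset W_T$ be a maximal set of points at mutual distance at least $1$. A ball of radius $R\le5\rho$ contains at most $C(1+R)^4$ of them. Let
\[
s=\sum_{p\in\mathcal P}\sum_{j=0}^2w_{p,j}\,\sigma_{p,j},
\]
where the $w_{p,j}$ are independent and uniformly distributed in the unit disk of $\C$. By Gaussian decay, for every choice of the coefficients,
\begin{equation}\label{bounds}
|s|+|\nabla s|+|\nabla^2s|\le C,\qquad |\dbar s|\le C\rho^{-6}.
\end{equation}
Put $\delta=\rho^{-5}$, and define $f=|s|+|\partial s|$ on $W_T$ and $f_+=|s|+\bigl|\partial s|_{\xi_+}\bigr|$ on $Y_+$. Both functions are $C$-Lipschitz. For $p\in\mathcal P$, let $E_p$ be the event that $f\le\delta$ or $f_+\le\delta$ at some point within distance $1$ of $p$.

Let $y$ be within distance $1$ of $p$. In the flat model, the vectors $(\sigma_{p,j}(y),\partial\sigma_{p,j}(y))\in\C^3$ have determinant $e^{-3\pi|z(y)|^2/2}$. So for large $\rho$ they form a basis with bounded norm and bounded inverse. Conditionally on all coefficients other than $w_{p,0},w_{p,1},w_{p,2}$, the vector $(s(y),\partial s(y))$ therefore has density at most $C$, and it lies in a ball of radius $C$. Hence
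\[
\operatorname{Prob}\bigl(f(y)\le C\delta\bigr)\le C'\delta^6,\qquad
\operatorname{Prob}\bigl(f_+(y)\le C\delta\bigr)\le C'\delta^4 ,
\]
with $C'$ also independent of $\rho$, $T$ and $k$. The unit ball around $p$ has a $\delta$-dense subset of at most $C\delta^{-4}$ points, and its intersection with $Y_+$ has one of at most $C\delta^{-3}$ points. By the Lipschitz bounds, $\operatorname{Prob}(E_p)\le C\delta$.

The event $E_p$ involves only coefficients $w_{p',j}$ with $p'$ within distance $2\rho$ of $p$. It is thus mutually independent of all events $E_{p'}$ with $p'$ at distance more than $4\rho$, that is, of all but $C\rho^4$ of them. Since $\delta\rho^4=1/\rho$, the local lemma applies when $\rho$ is large. Fix such a $\rho$, large enough also that $|\dbar s|<\delta/4$ in \eqref{bounds}, and then fix $T$. For every large $k$ we obtain a section $s_k$ with
\begin{equation}\label{transverse}
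f>\delta\ \text{ on }W_T,\qquad f_+>\delta\ \text{ on }Y_+,\qquad|\dbar s_k|<\delta/4 .
\end{equation}

\smallskip
\emph{Step 3: closing up the zero set.} On the shell $\{T\le t\le T+1\}$, the $s_k$ are functions on a fixed compact manifold, and they are bounded in $C^2$ by \eqref{bounds}. Pass to a subsequence which converges there in $C^1$. Let $s_*$ be a term far enough along this subsequence, and discard the earlier terms. With a fixed cutoff in $t$, change $s_k$ on the shell so that it equals $s_*$ near $\{t=T\}$ and is unchanged near $\{t=T+1\}$. This change is $C^1$-small, so by \eqref{transverse}
\begin{equation}\label{positive}
|\dbar s_k|<|\partial s_k|\quad\text{at all zeros of $s_k$ in }W_T .
\end{equation}
Extend $s_*$ to a function on $\{t\le T\}$ which is transverse to zero and equals $1$ for $t\le T-1$, and use this one extension for all $k$. Let $S_k$ be the zero set of the resulting section of $L_k$. It is a smooth surface in $W_{T-2}\cong W$, dual to $b_k$. By \eqref{positive} it is symplectic in $W_T$; see \cite[Section 1]{D}. By \eqref{transverse}, $\nabla s_k$ restricts to an orientation preserving isomorphism $\xi_+\to L_k$ along $\partial S_k$. So $\partial S_k$ is positively transverse. For a regular value $T'$ slightly larger than $T$, the piece $F=S_k\cap\{t\le T'\}$ does not depend on $k$.

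We claim that $\dfc(S_k)$ does not depend on $k$ either. It is the Chern number of the line bundle
\[
\Delta=TS_k\otimes NS_k\otimes(\det\nolimits_{\C} TW)^{-1},
\]
relative to the trivialization over $\partial S_k$ given by $n$ and $v$. Where \eqref{positive} holds, the maps $\partial s_k+\kappa\,\dbar s_k\colon TW\to L_k$, for $0\le\kappa\le1$, are all surjective. Their kernels deform $TS_k$ to a complex line field, and this trivializes $\Delta$. Along $\partial S_k$ all these maps are isomorphisms on $\xi_+$, so the two trivializations of $\Delta$ over $\partial S_k$ are homotopic. Thus $\dfc(S_k)$ is a relative Chern number of $\Delta$ over $F$, computed from $s_*$ alone. This proves the claim.

\smallskip
\emph{Step 4: connectedness.} The number of components of $S_k$ meeting $F$ is bounded. A closed component $\Sigma$ disjoint from $F$ is symplectic, so
\[
\Sigma\cdot\Sigma=\Sigma\cdot S_k=k\int_\Sigma\omega_k>0 .
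\]
Disjoint surfaces of positive square are linearly independent in homology, so there are at most $b_2(W)$ such components. By Lemma~\ref{defect}(c), we can join all components that meet the same component of $Y_+$ without changing the defect. If $Y_+\neq\emptyset$ but $\partial S_k=\emptyset$, add a small disk bounded by a standard transverse unknot. The number of components is now bounded independently of $k$. We join them by tubes, which lowers the defect by a bounded amount.
\end{proof}

An overtwisted end allows us to improve this bounded defect to one that grows linearly with $k$.

\begin{proposition}\label{strict}
Let $(W,J)$ have overtwisted negative end, and a symplectic structure with class dual to $A\in H_2(W,Y_+;\Z)$. Then for some $k\geq1$ the class $kA$ is represented by a connected transverse surface $S$ with $\dfc(S)>0$, and with $\partial S\neq\emptyset$ if $Y_+\ne\emptyset$.
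\end{proposition}

\begin{proof}
The boundary of an overtwisted disk in $Y_-$ has two stabilizations. They are unknots with Thurston--Bennequin invariant $-1$, and their rotation numbers differ by $2$. Let $\Lambda$ be one whose rotation number is nonzero. Let $U$ be the Weinstein cobordism from $Y_0=(Y_-)_\Lambda$ to $Y_-$ given by (S1). Glue it below $W$, and call the result $(W^+,J^+)$. The primitive of $\omega$ near $Y_-$ extends over $U$, so the class of the symplectic structure on $W^+$ is dual to the image of $A$ in $H_2(W^+,Y_+)$.

The Lagrangian cocore and the disk spanning $\Lambda$ form a sphere $M$ of square zero, which we push into the interior of $U$. Over the cocore, $\det_\C TU$ is trivialized by the Lagrangian tangent planes. Hence $\langle c_1(J^+),M\rangle$ is the rotation number of $\Lambda$, up to sign. Orient $M$ so that $m=\langle c_1(J^+),M\rangle>0$.

Add to the symplectic form $\epsilon$ times a closed $2$-form dual to $M$ and supported near $M$, where $\epsilon>0$ is small and rational. We get a symplectic structure on $(W^+,J^+)$ with class dual to $A+\epsilon M$. By Proposition~\ref{Donaldson}, for infinitely many $k$ with $k\epsilon\in\Z$, there is a connected transverse surface $S_k\subset W^+$ in the class $kA+k\epsilon M$ whose defect with respect to $J^+$ is at least $-C_0$. It has boundary if $Y_+\neq\emptyset$.

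Smoothly, $W^+$ is obtained from $W$ by attaching a $2$-handle along a $0$-framed unknot. This handle is cancelled by a $3$-handle attached along a sphere parallel to $M$. So $W^+$ embeds in the union of $W$ and an external collar of $Y_-$. We identify this union with $W$, extending $J$ over the collar. There $M$ is null-homologous, so $S_k$ represents $kA$.

It remains to compare the two defects of $S_k$. The terms $\chi$ and $e$ are the same. The structures $J^+$ and $J$ agree on the original copy of $W$, so the difference of their Chern classes is a class in $H^2(W^+,W)$. It vanishes on $A$ and takes the value $m$ on $M$. Therefore
\[
\dfc_J(S_k)=\dfc_{J^+}(S_k)+k\epsilon m\ \ge\ k\epsilon m-C_0 ,
\]
which is positive for large $k$.
\end{proof}

\section{Proofs of main theorems}\label{Sec:Proofs}

\begin{proof}[Proof of Theorem~\ref{main}]
Proposition~\ref{strict} shows that (i) implies (ii). Conversely, let $S$ be as in (ii), with $[S]=kA$. Apply Proposition~\ref{forms} with $S_1=S$ and $t_1=1/k$. We are in case (a) if $Y_+\ne\emptyset$. Otherwise we are in case (b), because $A\cdot S=kA\cdot A>0$.
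\end{proof}

\begin{proof}[Proof of Corollary~\ref{Liouville}]
A Liouville structure has class zero. Theorem~\ref{main} then gives a connected transverse surface $S$ with boundary, with $\dfc(S)>0$ and $[S]=0$ in $H_2(W,Y_+;\Z)$. Such a surface is homologous to a connected Seifert surface in $Y_+$, and Lemma~\ref{defect}(d) gives the required inequality.

Conversely, suppose that the slice-Bennequin inequality fails. By Lemma~\ref{defect}(c) and (d), condition (ii) holds for $A=0$. So there is a symplectic structure $(\omega,\alpha)$ of class zero. This means that $\omega=d\lambda$ with $\lambda|_{Y_-}=\alpha$. We make $Y_+$ strongly convex by Eliashberg's argument \cite{E2}. Let $\mu=\lambda|_{Y_+}$, and let $\alpha_+$ be a contact form for $\xi_+$. After changing $\lambda$ by an exact form supported near $Y_+$, we can choose a collar on which $\lambda=\mu+\tau\alpha_+$ with $\tau\le0$. Since $\alpha_+\wedge(d\mu+\tau\,d\alpha_+)>0$ for all $\tau\ge0$, the same formula defines a Liouville form on $[0,R]\times Y_+$, whose differential is positive on $\xi_+$. For large $R$ the form $\mu+R\alpha_+$ is contact, and its kernel is isotopic to $\xi_+$ by Gray's theorem. Attaching this collar gives the required Liouville structure.
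\end{proof}

\begin{remark}
The condition in Corollary~\ref{Liouville} involves neither $J$ nor $\xi_-$. For $W=Y\times[0,1]$, it says that $(Y,\xi)$ is the convex end of a Liouville concordance with overtwisted concave end exactly when the slice-Bennequin inequality for $\xi$ fails in $Y\times[0,1]$. Hedden and Raoux conjectured that the inequality holds whenever $\xi$ is tight, and proved it when the contact invariant of $\xi$ is nonzero \cite{HR}. Their conjecture is thus equivalent to the nonexistence of Liouville concordances from overtwisted to tight contact structures.
\end{remark}

\begin{proof}[Proof of Theorem~\ref{closed}]
Let $W$ be the complement of an open ball around $p$, with $Y_-=S^3$ and $Y_+=\emptyset$. Every plane field on $S^3$ is homotopic to an overtwisted contact structure \cite{E1}. So any almost complex structure on $X\setminus\{p\}$, after a homotopy, makes $W$ an almost complex cobordism with overtwisted negative end. Symplectic structures on $W$ give forms with a conical singularity when the negative half of the symplectization is attached, and all such forms arise in this way. A connected surface of genus $g$ in the class $kA$ has defect
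\[
2-2g+k^2A\cdot A+k\,K\cdot A .
\]
So condition (ii) of Theorem~\ref{main} says that $N(A)<K\cdot A$. This proves (b).

For (a), write the dual of the given class as $A=\sum t_iA_i$, where $t_i>0$ and the $A_i$ are integral classes so close to the ray of $A$ that $A_i\cdot A_j>0$ for all $i$ and $j$. Represent the $A_i$ by connected surfaces $S_i\subset W$ in general position. A negative point of $S_i\cap S_j$ can be cancelled against a positive one, by adding to $S_i$ a tube along an arc in $S_j$. So we may assume that all double points are positive.

Every integral lift of $w_2(X)$ is the first Chern class of an almost complex structure on $X\setminus\{p\}$. Fix a lift $c$, and take $J$ with $c_1(J)=c-2\ell\,\mathrm{PD}(A_1)$. For large $\ell$ all the $S_i$ have positive defect, and Proposition~\ref{forms}(b) applies.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{near}]
Each standard model has a primitive which vanishes along $Z$ and restricts to an overtwisted contact form on the convex boundary of a thin tube around $Z$ \cite{H}. Let $W$ be the complement of these tubes. A near-symplectic form as in the statement restricts to a symplectic structure on $W$, if the tubes are thin enough, and its class in $H^2(W,Y_-)\cong H^2(X,Z)$ is unchanged. Conversely, given a symplectic structure on $W$, we glue in a small multiple of the models through a piece of the symplectization. The corollary is now Theorem~\ref{main} with $Y_+=\emptyset$.
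\end{proof}

\begin{proof}[Proof of Theorem~\ref{genus}]
It suffices to prove the second assertion, since the first follows by taking $B_k=kA$. Let $F$ be a connected surface in the class $k_0A$, and put $\nu=-\chi(F)-F\cdot F$. We must show that the upper limit is at most $\nu/k_0$. Passing to a subsequence, we may assume that it is a limit.

Let $W$ be the complement of a tubular neighborhood of a small unknotted circle disjoint from $F$. It is the boundary sum of the punctured $X$ and $S^2\times D^2$. So $H_2(W)=H_2(X)\oplus\Z M$, where the sphere $M=S^2\times\{0\}$ has square zero and is null-homologous in $X$. Choose an almost complex structure $J$ on $W$ with $\langle c_1(J),M\rangle=2$. As before, we regard $(W,J)$ as a cobordism with overtwisted negative end and $Y_+=\emptyset$.

Take $\ell$ push-offs of $F$ meeting positively, and smooth their double points. The result is a connected surface $F_\ell$ with $\chi(F_\ell)+F_\ell\cdot F_\ell=-\ell\nu$. Tubing it to $|j|$ parallel copies of $\pm M$ changes neither its Euler characteristic nor its square. We get a surface in the class $\ell k_0A+jM$, of defect
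\[
-\ell\nu-\langle c_1(J),\ell k_0A\rangle-2j .
\]
Defects are even, so we can choose $j\in\Z$ to make this equal to $2$. By Proposition~\ref{forms}, $(W,J)$ has a symplectic structure dual to $\hat A=A+\frac{j}{\ell k_0}M$, and
\[
-\langle c_1(J),\hat A\rangle=\frac{\ell\nu+2}{\ell k_0}.
\]
Apply Proposition~\ref{Donaldson} to the duals of the classes $\hat B_k=B_k+\lfloor kj/\ell k_0\rfloor M$, which satisfy $\hat B_k/k\to\hat A$. The resulting surfaces represent $B_k$ in $X$, and $\hat B_k\cdot\hat B_k=B_k\cdot B_k$. So for infinitely many $k$,
\[
2g(B_k)-2-B_k\cdot B_k\ \le\ -\langle c_1(J),\hat B_k\rangle+C_0 .
\]
Dividing by $k$, we see that the limit is at most $(\ell\nu+2)/\ell k_0$. Now let $\ell\to\infty$.
\end{proof}

\begin{example}
Suppose that $X$ has a symplectic form dual to $A$, with canonical class $K_0$. Donaldson's surfaces \cite{D} minimize genus by the symplectic Thom conjecture \cite{OS}, so Theorem~\ref{genus} gives $N(A)=K_0\cdot A$. By Theorem~\ref{closed}, the canonical classes of forms dual to $A$ with one overtwisted conical point are exactly the integral lifts $K$ of $w_2(X)$ with $K\cdot A>K_0\cdot A$. For the class $H$ of a line in $\CP^2$, these are the classes dual to $-H,\,H,\,3H,\dots$. The next class, $-3H$, is that of the Fubini--Study form, and it does not occur with an overtwisted link.
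\end{example}

\begin{remark}
Since forms can be rescaled, Theorem~\ref{main} covers all rational classes. For irrational classes we have proved a sufficient condition, Proposition~\ref{forms}(b), but not an equivalence. We have also said nothing about uniqueness. It would be interesting to know when two of these forms with the same formal data are deformation equivalent.
\end{remark}

\begin{thebibliography}{99999}

\bibitem{AS} N. Alon and J.\,H. Spencer, {\em The probabilistic method,} 4th ed., Wiley, 2016.

\bibitem{Au} D. Auroux, {\em A remark about Donaldson's construction of symplectic submanifolds,} J. Symplectic Geom. {\bf 1} (2002), 647--658.

\bibitem{ADK} D. Auroux, S.\,K. Donaldson and L. Katzarkov, {\em Singular Lefschetz pencils,} Geom. Topol. {\bf 9} (2005), 1043--1114.

\bibitem{B} R.\,\.I. Baykur, {\em Existence of broken Lefschetz fibrations,} Int. Math. Res. Not. (2008), arXiv:0801.3139.

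\bibitem{BS} R.\,\.I. Baykur and O. Saeki, {\em Simplifying indefinite fibrations on $4$-manifolds,} Trans. Amer. Math. Soc. {\bf 376} (2023), arXiv:1705.11169.

\bibitem{DG} F. Ding and H. Geiges, {\em Symplectic fillability of tight contact structures on torus bundles,} Algebr. Geom. Topol. {\bf 1} (2001), 153--172.

\bibitem{D} S.\,K. Donaldson, {\em Symplectic submanifolds and almost-complex geometry,} J. Differential Geom. {\bf 44} (1996), 666--705.

\bibitem{E1} Y. Eliashberg, {\em Classification of overtwisted contact structures on $3$-manifolds,} Invent. Math. {\bf 98} (1989), 623--637.

\bibitem{E2} Y. Eliashberg, {\em A few remarks about symplectic filling,} Geom. Topol. {\bf 8} (2004), 277--293.

\bibitem{EM} Y. Eliashberg and E. Murphy, {\em Making cobordisms symplectic,} J. Amer. Math. Soc. {\bf 36} (2023), 1--29, arXiv:1504.06312.

\bibitem{EL} P. Erd\H{o}s and L. Lov\'asz, {\em Problems and results on $3$-chromatic hypergraphs and some related questions,} in Infinite and finite sets II, North-Holland, 1975, 609--627.

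\bibitem{Ga} D.\,T. Gay, {\em Symplectic $2$-handles and transverse links,} Trans. Amer. Math. Soc. {\bf 354} (2002), 1027--1047.

\bibitem{GK1} D.\,T. Gay and R. Kirby, {\em Constructing symplectic forms on $4$-manifolds which vanish on circles,} Geom. Topol. {\bf 8} (2004), 743--777.

\bibitem{GK2} D.\,T. Gay and R. Kirby, {\em Constructing Lefschetz-type fibrations on four-manifolds,} Geom. Topol. {\bf 11} (2007), 2075--2115.

\bibitem{GS} D.\,T. Gay and A.\,I. Stipsicz, {\em Symplectic surgeries and normal surface singularities,} Algebr. Geom. Topol. {\bf 9} (2009), 2203--2223.

\bibitem{Ge} H. Geiges, {\em An introduction to contact topology,} Cambridge University Press, 2008.

\bibitem{HR} M. Hedden and K. Raoux, {\em $4$-dimensional aspects of tight contact $3$-manifolds,} Proc. Natl. Acad. Sci. USA {\bf 118} (2021), arXiv:2010.13162.

\bibitem{H} K. Honda, {\em Local properties of self-dual harmonic $2$-forms on a $4$-manifold,} J. Reine Angew. Math. {\bf 577} (2004), 105--116.

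\bibitem{IMP} A. Ibort, D. Mart\'inez-Torres and F. Presas, {\em On the construction of contact submanifolds with prescribed topology,} J. Differential Geom. {\bf 56} (2000), 235--283.

\bibitem{KM} P.\,B. Kronheimer and T.\,S. Mrowka, {\em Monopoles and contact structures,} Invent. Math. {\bf 130} (1997), 209--255.

\bibitem{Lek} Y. Lekili, {\em Wrinkled fibrations on near-symplectic manifolds,} Geom. Topol. {\bf 13} (2009), 277--318.

\bibitem{LM} T.-J. Li and C.\,Y. Mak, {\em Symplectic divisorial capping in dimension $4$,} J. Symplectic Geom. {\bf 17} (2019), 1835--1852.

\bibitem{Mo} J.-P. Mohsen, {\em Transversalit\'e quantitative en g\'eom\'etrie symplectique: sous-vari\'et\'es et hypersurfaces,} arXiv:1307.0837.

\bibitem{MR} T. Mrowka and Y. Rollin, {\em Legendrian knots and monopoles,} Algebr. Geom. Topol. {\bf 6} (2006), 1--69.

\bibitem{OS} P. Ozsv\'ath and Z. Szab\'o, {\em The symplectic Thom conjecture,} Ann. of Math. {\bf 151} (2000), 93--124.

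\bibitem{T} C.\,H. Taubes, {\em Seiberg--Witten invariants and pseudo-holomorphic subvarieties for self-dual, harmonic $2$-forms,} Geom. Topol. {\bf 3} (1999), 167--210.

\end{thebibliography}
\end{document}
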